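\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{step}{Step}[thm]
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sG}{\mathcal G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gen}{genus}
\DeclareMathOperator{\GL}{GL}

\title[Semi-ampleness of relative canonical divisors]{Relative canonical divisors of complete smooth families of non-uniruled good minimal models are semi-ample in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
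Let $f:X\to Y$ be a smooth morphism of projective schemes in characteristic $p>0$, with connected non-uniruled fibers. We prove that if $K_{X/Y}$ is semi-ample over $Y$, then it is semi-ample. More generally, it suffices that the general Iitaka fibers of the fibers of $f$ are not ruled. We also describe the curves that $K_{X/Y}$ contracts.

This answers, for such families, the positive characteristic form of Shokurov's question on the semi-ampleness of the moduli part. Keel proved semi-ampleness for families of stable curves in 1999, and Patakfalvi proved nefness in all dimensions in 2014. Here the dimensions, the Kodaira dimension of the fibers and the prime $p$ are arbitrary.
\end{abstract}
\maketitle

\section{Introduction}
\emph{The ground field $k$ is algebraically closed of characteristic $p>0$.}

The positivity theory of a family $f:X\to Y$ of minimal models rests on two principles:
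\begin{itemize}
\item the relative canonical divisor $K_{X/Y}$ is non-negative, and
\item it vanishes along a direction of $Y$ only if the fibers do not vary in that direction.
\end{itemize}
Their strongest form would be that a multiple of $K_{X/Y}$ defines a morphism. Shokurov conjectured such a statement for the moduli part of a general fibration \cite{Sho13}. For a smooth family, the moduli part is $K_{X/Y}$ itself. What is known depends on:
\begin{itemize}
\item the characteristic: the relative canonical divisor of the universal stable curve is semi-ample in characteristic $p$, but not in characteristic zero \cite{Kee99}. So the conjecture fails for log canonical fibers over $\mathbb C$ \cite{ACSS21}.
\item the Kodaira dimension of the fibers: for log Calabi--Yau fibers over $\mathbb C$, semi-ampleness was proved by Hodge theory \cite{BFMT25}. For other good minimal models over $\mathbb C$, there are bigness theorems \cite{Kaw85} and ample line bundles on moduli spaces \cite{Vie95,Jia26}.
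\item the positivity one asks for: in characteristic $p$, nefness is known for $F$-pure fibers with semi-ample canonical divisor \cite{Pat14}. Assuming the minimal model program and log resolutions, there is also a nefness theorem for log canonical fibers over a curve \cite{Ben23}.
\end{itemize}
For fibers of intermediate Kodaira dimension, the usual approach is to apply a canonical bundle formula to the relative Iitaka fibration. In characteristic $p$ this formula can fail \cite{Wit21}, and the base of that fibration can be very singular. Our proof does not use it.

\subsection{The non-uniruled case.}

\begin{thm}[\scshape Special case of Theorem \ref{thm:main}]\label{thm:special}
Let $f:X\to Y$ be a smooth morphism of projective schemes whose geometric fibers are connected and not uniruled. If $K_{X/Y}$ is $f$-semi-ample, then it is semi-ample.
\end{thm}

This gives abundance for the total space.

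\begin{cor}\label{cor:abundance}
In the situation of Theorem \ref{thm:special}, if $Y$ is smooth and $K_Y$ is semi-ample, then $K_X$ is semi-ample.
\end{cor}

\subsection{Uniruled fibers and the contracted curves.}
In characteristic $p$, a minimal model can be uniruled. The general statement allows this. By the \emph{Iitaka fiber} of a variety with semi-ample canonical divisor we mean the geometric generic fiber of its Iitaka fibration, with the reduced structure.

\begin{thm}\label{thm:main}
Let $f:X\to Y$ be a smooth surjective morphism of projective schemes with connected fibers. Assume that $K_{X/Y}$ is $f$-semi-ample, and that no geometric fiber of $f$ has a ruled Iitaka fiber. Then the following hold:
\begin{enumerate}
\item\label{itm:semi} {\scshape Semi-ampleness.} The divisor $K_{X/Y}$ is semi-ample.
\item\label{itm:iso} {\scshape Isotriviality.} If $\gamma\subseteq X$ is a curve with $K_{X/Y}\cdot\gamma=0$, then all closed fibers over $f(\gamma)$ are isomorphic.
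\item\label{itm:ample} {\scshape Ampleness.} If $Y$ contains no curve over which all closed fibers are isomorphic, then a multiple of $K_{X/Y}$ is the pullback of an ample divisor on the base of the relative Iitaka fibration.
\end{enumerate}
\end{thm}

The last assumption holds whenever the Iitaka fibrations of the fibers are generically smooth. For surfaces we obtain:

\begin{cor}\label{cor:surface}
Let $p\geq5$, and let $f:X\to Y$ be a smooth morphism of projective schemes whose geometric fibers are connected surfaces with nef canonical divisor. Then $K_{X/Y}$ is semi-ample.
\end{cor}

We do not settle Shokurov's question in full. Singular fibers, boundary divisors and non-complete bases are not treated here. Neither are ruled Iitaka fibers, such as those of quasi-elliptic surfaces.

\subsection{Outline of the argument}
Write $N=K_{X/Y}$, and let $H$ be ample on $Y$. The main point is Theorem \ref{thm:technical}: if the fibers vary maximally, then $N\cdot\gamma\geq\varepsilon f^*H\cdot\gamma$ for all curves $\gamma$ meeting a fixed open set. To prove it, we restrict the family to a curve $C\to Y$. We measure a divisor $D$ by the largest multiple $\psi(D)$ of a fiber that can be subtracted from it. We must bound $\deg H|_C$ by $\psi(N)$, uniformly in $C$.
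\begin{enumerate}
\item Let $A$ be ample on $X$. By semi-positivity, the nef threshold of $A+m'N$ is at least $\psi(A+mN)$ once $m'$ is large compared to $m$. By the pigeonhole principle, the two thresholds of $A+mN$ nearly agree for some $m$.
\item The degree of $A+mN$ on the fibers of $f$ grows with $m$, so this does not yet bound their variation. Its degree on the Iitaka fibers does not grow, and we get models of these of small height.
\item We construct a rational map on $X$ that is intrinsic to the polarized Iitaka fibers and generically finite on them. It is independent of $m$, and it has small threshold by the previous point.
\item This map and $N$ give a birational model of the fibers of $f$ of bounded degree and small height. That bounds $\deg H|_C$.
\end{enumerate}
Semi-ampleness then follows by induction on $Y$, using Keel's theorem and gluing along the relation of isomorphism of fibers.

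Several techniques come from earlier work. Controlling variation through Hilbert points is the idea behind Koll\'ar's ampleness lemma \cite{Kol90} and Viehweg's work \cite{Vie95}. Lemma \ref{lem:threshold} is the perturbation argument of \cite[\S5]{PZ19} and \cite[\S7]{EP23}. Lemma \ref{lem:sections} adapts Keeler's combination of Frobenius traces and regularity \cite{Klr08}. Proving semi-ampleness by first forming a quotient by a closed equivalence relation is also the strategy of \cite{BFMT25}.

\section{Notation and definitions}
Schemes are separated and of finite type over $k$, and varieties are integral. The assumptions and conclusions of Theorem \ref{thm:main} allow us to enlarge $k$, so we assume that $k$ is uncountable. We write $\Fr$ for the absolute Frobenius.

\begin{notation}\label{not:main}
Let $f:X\to Y$ be as in Theorem \ref{thm:main}. We may assume that it has constant relative dimension $n\geq1$. Put $N=K_{X/Y}$, and fix very ample divisors $A$ on $X$ and $H$ on $Y$. Let $g:X\to Z$ be the relative Iitaka fibration. Thus $g_*\sO_X=\sO_Z$, and $rN\sim g^*N_Z$ for an integer $r>0$ and a Cartier divisor $N_Z$ that is very ample over $Y$.
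\end{notation}

\begin{defn}
Let $C$ be a smooth projective curve with generic point $\eta$.
\begin{enumerate}
\item Let $W\to C$ be a surjective morphism from a normal projective variety, and let $F$ be a closed fiber. For a $\bQ$-divisor $D$ on $W$, put
\[
\psi_W(D)=\sup\{t\in\bQ\mid D-tF \text{ is $\bQ$-linearly equivalent to an effective divisor}\}.
\]
\item A hypersurface $S$ in a projective space over $k(C)$ defines a morphism from $C$ to the projective space of equations. The \emph{height} $\hgt(S)$ is the degree of the pullback of $\sO(1)$.
\end{enumerate}
\end{defn}

If $W\to C$ factors through a smooth curve $\Gamma$, then adding the pullback of a divisor of degree $e$ on $\Gamma$ increases $\psi_W$ by $e/\deg(\Gamma/C)$.

We use the following results.

\begin{thm}[{\cite[Theorem 3.10]{Pat14}}]\label{thm:nef}
Let $W\to C$ be a smooth projective morphism with connected fibers onto a smooth projective curve. Let $\Delta\geq0$ be a $\mathbb Z_{(p)}$-divisor containing no fiber. If the general fiber of $(W,\Delta)$ is sharply $F$-pure and $K_{W/C}+\Delta$ is semi-ample over $C$, then $K_{W/C}+\Delta$ is nef.
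\end{thm}

In particular, $N$ and $N_Z$ are nef.

\begin{thm}[{\cite[Theorem 0.2, Lemma 1.4]{Kee99}}]\label{thm:keel}
A nef line bundle on a projective scheme is semi-ample if it is so on a closed subset containing all subvarieties on which it is not big. Semi-ampleness can be checked after a finite universal homeomorphism.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{CT20}}]\label{thm:CT}
A line bundle that is semi-ample on all fibers of a projective morphism is relatively semi-ample.
\end{thm}

As $k$ is uncountable, it suffices here to check the closed fibers.

\begin{thm}[{\cite[Theorem 6, Corollary 48]{Kol12}}]\label{thm:quotient}
Let $Q$ be a projective scheme with a closed equivalence relation whose classes are finite. Then there is a finite surjection $Q\to\overline Q$ onto a proper scheme whose closed fibers are the classes.
\end{thm}

\section{Thresholds and sections over a curve}
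In this section $W$ is a normal projective variety of dimension $n+1$, mapping onto a smooth projective curve $C$, and $\psi=\psi_W$.

\begin{lem}\label{lem:siu}
If $D$ is nef and $D^n\cdot F>0$, then
\[
0\leq\psi(D)\leq \frac{D^{n+1}}{D^n\cdot F}\leq(n+1)\psi(D).
\]
\end{lem}

\begin{proof}
The first inequality holds because $D+\varepsilon F$ is big for $\varepsilon>0$. For the second, intersect $D-tF$ with $D^n$. The third is Siu's criterion \cite[Theor 2.2.15]{Laz04}: for $t\geq0$, the divisor $D-tF$ is big if $D^{n+1}>(n+1)tD^n\cdot F$.
\end{proof}

\begin{lem}\label{lem:threshold}
Let $W=X\times_YC$ for a morphism $C\to Y$. Let $Q$ be a Cartier divisor on $W$ that is semi-ample over $C$, and put $b=Q\cdot A^{n-1}\cdot F$. Then $Q+(b+1)N-\psi(Q)F$ is nef.
\end{lem}

\begin{proof}
Let $0\leq D\sim m(Q-tF)$. After increasing $t$, we may assume that $D$ contains no fiber. On a fiber, $D$ has multiplicity at most $mb$ at every point. Hence $(W,\lambda D)$ has sharply $F$-pure fibers whenever $0<\lambda\in\mathbb Z_{(p)}$ and $\lambda mb<1$. By Theorem \ref{thm:nef}, $N+\lambda m(Q-tF)$ is nef. Let $\lambda m$ tend to $1/(b+1)$, and $t$ to $\psi(Q)$.
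\end{proof}

\begin{lem}\label{lem:sections}
Assume that $W_\eta$ is geometrically integral. Let $P$ be a nef Cartier divisor on $W$ that is free and big over $C$. For $j,e\geq1$, let $V_{j,e}$ be the image of the trace map
\[
H^0(W_\eta,K_W+p^ejP)\to H^0(W_\eta,K_W+jP).
\]
\begin{enumerate}
\item\label{itm:span} For $e\gg0$, the $k(C)$-span of $H^0(W,K_W+jP+2F)$ contains $V_{j,e}$.
\item\label{itm:bir} Some $n+2$ global sections of $K_W+(n+2)P+2F$ map $W_\eta$ birationally onto a hypersurface.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi:W\to\overline W$ be the birational contraction over $C$ defined by $P$. Write $P=\pi^*\overline P$ and $\mathcal K_e=\Fr^e_*\pi_*\omega_W$. Let $\mathcal V$ be the pushforward of $\mathcal K_e(j\overline P)$ to $C$, and let $F$ lie over $c\in C$. As $j\overline P+F$ is ample on $\overline W$, for $e\gg0$ we have
\[
H^1(C,\mathcal V(c))\subseteq H^1\big(\overline W,\pi_*\omega_W(p^e(j\overline P+F))\big)=0.
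\]
So $\mathcal V(2c)$ is generated by global sections at $c$, and hence at $\eta$. Applying the trace gives \eqref{itm:span}.

For \eqref{itm:bir}, let $\sigma$ be the finite morphism from $\overline W_\eta$ to projective space defined by $|\overline P|$. By Serre vanishing, $\sigma_*\mathcal K_e(n+1)$ is $0$-regular for $e\gg0$, and so it is globally generated. The trace is generically surjective. Therefore $V_{n+1,e}$ spans the generic stalk of $\sO_W(K_W+(n+1)P)$ over the function field of $\sigma(\overline W_\eta)$. Since
\[
V_{n+2,e}\supseteq V_{n+1,e}\cdot H^0(W_\eta,P),
\]
the ratios of elements of $V_{n+2,e}$ generate $k(W)$. By \eqref{itm:span}, the global sections of $K_W+(n+2)P+2F$ define a birational map on $W_\eta$. Compose it with a general projection. This can be chosen over $k$, since $k$-points are Zariski dense in the space of projections.
\end{proof}

\section{Isomorphic fibers and heights}

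\begin{notation}\label{not:relation}
Let $I\to Y\times Y$ be the scheme of isomorphisms $\iota:X_y\to X_{y'}$ such that $\iota^*A\equiv A$. For closed points, we write $y\approx y'$ if such an $\iota$ exists. We write $z\approx z'$ in $Z$ if $z=g(x)$ and $z'=g(\iota(x))$ for some $\iota$ and $x$. The fibers of $g$ in $X_y$ are, as sets, the fibers of the Iitaka fibration of $X_y$. Hence every $\iota$ respects them, and both relations are equivalence relations. The word \emph{class} refers to these relations.
\end{notation}

\begin{lem}\label{lem:classes}
Both relations are closed, and the following hold:
\begin{enumerate}
\item\label{itm:num} The two pullbacks of $N_Z$ to the relation in $Z\times Z$ are numerically equivalent.
\item\label{itm:torsion} The divisor $N_Z$ is torsion on each class in $Z$.
\item\label{itm:curve} An $N_Z$-trivial curve that lies over a single class in $Y$ is contained in a class in $Z$.
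\end{enumerate}
\end{lem}

\begin{proof}
The graph of $\iota$ has Hilbert polynomial $\chi(X_y,2mA)$, so $I$ is of finite type. We check that it is proper by the valuative criterion. Over a discrete valuation ring, $\iota^*A$ extends from the generic fiber to a line bundle that is numerically equivalent to $A$ on both fibers. This extension is therefore ample. The fibers of $f$ carry pluricanonical forms, so they are not ruled. By \cite[Theorem 2]{MM64}, a polarized isomorphism between generic fibers of smooth families with non-ruled special fibers extends. Thus $I$ is proper, and the relations are closed. Point \eqref{itm:num} holds because $\iota$ identifies the canonical bundles.

For \eqref{itm:torsion}, fix $x_0\in X_{y_0}$, and let $I_0\subseteq I$ consist of the isomorphisms with source $X_{y_0}$. Those with target $X_{y_0}$ form a proper group scheme. Its $k$-points therefore act on $H^0(X_{y_0},rN)$ through a finite group. The product of the translates of a general section is an invariant section $s$ of some $mrN$, with $s(x_0)\neq0$. The rule $\iota\mapsto(\iota_*s)(\iota(x_0))$ defines a morphism from $I_0$ to the total space of $\sO_Z(mN_Z)$ that avoids the zero section. Its image is proper. It maps bijectively onto the class of $g(x_0)$, since $\iota_*s$ depends only on the target of $\iota$ and is constant along the reduced fibers of $g$. So $mN_Z$ becomes trivial after a finite universal homeomorphism onto the class. This proves \eqref{itm:torsion}.

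For \eqref{itm:curve}, the given curve is dominated by a curve in $I_0\times X_{y_0}$, for a suitable $y_0$. Its projection to $X_{y_0}$ has canonical degree zero, and hence lies in one fiber of $g$.
\end{proof}

Since the relation on $Y$ is closed, the points with finite class form an open set. If $Y$ is a variety and this set is not empty, we say that $f$ has \emph{maximal variation}.

\begin{lem}\label{lem:height}
Let $U\subseteq Y$ be an open set of points with finite class. Let $A_1$ be a very ample divisor on $X$ without higher cohomology on the fibers of $f$. Then there is a constant $c$ with the following property. If $C\to Y$ meets $U$, and $n+2$ sections of $A_1$ on $X_\eta$ map $X_\eta$ birationally onto a hypersurface $S$, then $\deg H|_C\leq c\hgt(S)$.
\end{lem}

\begin{proof}
The degree of $S$ is bounded, so its equation lies in a finite union $T$ of projective spaces. Consider the tuples $(S,y,s_0,\dots,s_{n+1})$ where $y\in U$ and the $s_i\in H^0(X_y,A_1)$ map $X_y$ birationally onto the integral hypersurface $S$. They form a constructible set. Let $\Sigma$ be its image in $T\times U$.

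We claim that $\Sigma\to T$ has finite fibers. Otherwise there are a smooth curve $B$, a non-constant morphism $B\to U$, and a birational map $X_B\dashrightarrow X_{y_0}\times B$ over $B$, for some $y_0$. A birational map between smooth projective varieties with nef canonical divisors is an isomorphism in codimension one, by the negativity lemma on its normalized graph. So, after shrinking $B$, our map is an isomorphism outside sets of codimension at least two in each fiber. The transform of $A$ is a Cartier divisor on $X_{y_0}\times B$, and its restrictions to the fibers are algebraically equivalent. Hence for $b,b'\in B$, the induced small map $X_b\dashrightarrow X_{b'}$ takes $A$ to a divisor algebraically equivalent to $A$. This divisor is ample, so the map is an isomorphism. Thus the image of $B$ lies in one class, a contradiction.

Now let $V\subseteq\Sigma$ be irreducible and locally closed, with closure $\overline V\subseteq T\times Y$. By the claim, $\sO_T(1)$ is big on $\overline V$. So $\sO_T(c)\boxtimes\sO_Y(-H)$ has a non-zero section on $\overline V$ for some $c$. This proves the inequality whenever $\eta$ maps to a point of $V$ at which the section does not vanish. We conclude by noetherian induction.
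\end{proof}

\section{A rational map intrinsic to the Iitaka fibers}\label{sec:intrinsic}
In this section and the next, $Y$ is a variety. Put $\nu=\dim Z-\dim Y$ and $d=n-\nu$.

The generic fiber of $g$ is geometrically irreducible, but it need not be geometrically reduced. Let $Z^\circ\subseteq Z$ be a smooth dense open set, which we shrink as needed. Let $Z'\to Z^\circ$ be the $q_0$-th power Frobenius, with $q_0$ so large that
\[
\sG=(X\times_ZZ')_{\mathrm{red}}\to Z'
\]
is flat with geometrically integral fibers $G$. Replacing $A$ by a multiple does not change Notation \ref{not:relation}. Doing so, we arrange the following, where $\sA=\sO_X(N+A)$:
\begin{enumerate}
\item[(A1)] On every geometric fiber of $f$, the trace map
\[
H^0\big(N+p^e(A+mN)\big)\to H^0(N+A+mN)
\]
is surjective for all $e\geq1$ and $m\geq0$.
\item[(A2)] On every $G$, the bundle $\sA$ is very ample, its positive powers have no higher cohomology, and $H^0(X,\sA)$ spans $H^0(G,\sA)$.
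\end{enumerate}
For (A1), apply relative Fujita vanishing \cite[Theorem 1.5]{Klr03} to the kernel of the trace of the relative Frobenius, which is a vector bundle, and iterate. For (A2), apply Serre vanishing to the generic $G$.

Put $\rho=h^0(G,\sA)$. Fix $l$ such that $\operatorname{Sym}^lH^0(G,\sA)\to H^0(G,\sA^l)$ is surjective and its kernel cuts out $G$. A basis $\mathbf e$ of $H^0(G,\sA)$ then determines an embedding of $G$ in $\bP^{\rho-1}$ and a Hilbert point $[G]_{\mathbf e}$ in a Grassmannian $\mathrm{Gr}$. We use Pl\"ucker coordinates on $\mathrm{Gr}$.

\begin{lem}\label{lem:intrinsic}
There are a rational map $\varphi:X\dashrightarrow\bP^a$ and forms $u_0,\dots,u_a$ of one bidegree $(j',j)$ on $\mathrm{Gr}\times\bP^{\rho-1}$ such that, for every geometric fiber $G$ of $\sG\to Z'$:
\begin{enumerate}
\item the map $\varphi$ is defined at the generic point of $G$, and $\varphi|_G$ is generically finite, and
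\item for a general basis $\mathbf e$, the sections $u_i([G]_{\mathbf e},\mathbf e)$ are not all zero, and they define $\varphi|_G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal B\to Z'$ be the $\GL_\rho$-torsor of bases. Let $\mathcal H$ be the closure of the image of the equivariant morphism
\[
\mathcal B\times_{Z'}\sG\to\mathrm{Gr}\times\bP^{\rho-1}.
\]
By Rosenlicht's theorem \cite{Ros56}, some invariant rational map $\mathcal H\dashrightarrow\bP^a$ separates the orbits in a dense invariant open set. Write it as $(u_0:\dots:u_a)$. Being invariant, it descends to a rational map on $\sG$.

Let $G$ be the geometric generic fiber. Two points of a suitable dense open subset of $G$ have the same image only if a projective automorphism of $G\subseteq\bP^{\rho-1}$ takes one to the other. There are finitely many such automorphisms. Otherwise $\mathbb G_a$ or $\mathbb G_m$ would act non-trivially on $G$, and $G$ would be ruled. So the map is generically finite on $G$.

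Finally, $k(\sG)^{q_0}\subseteq k(X)$. After replacing each $u_i$ by $u_i^{q_0}$, the map therefore descends to $X$. Both assertions hold for the generic fiber, and so they hold for all fibers after shrinking $Z^\circ$.
\end{proof}

\section{The main technical theorem}

\begin{thm}\label{thm:technical}
In the situation of Notation \ref{not:main}, assume that $Y$ is a variety and that $f$ has maximal variation. Then there are a dense open set $U\subseteq Y$ and a number $\varepsilon>0$ such that
\[
N\cdot\gamma\geq\varepsilon f^*H\cdot\gamma
\]
for every curve $\gamma\subseteq X$ meeting $f^{-1}(U)$.
\end{thm}

\begin{proof}
We keep the notation of Section \ref{sec:intrinsic}. Choose sections of a divisor $A_2$ on $X$ that define $\varphi$. Choose $U$ inside the image of $Z^\circ$, such that all its points have finite class and these sections do not all vanish on any fiber over $U$.

Fix a smooth projective curve $C\to Y$ meeting $U$. Intersection numbers and $\psi$ are taken on the smooth variety $X_C=X\times_YC$ unless stated otherwise. Put
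\[
\delta=\deg H|_C,\qquad\beta=\psi(N)+\gen(C)+1.
\]
Fix also an integer $s\geq1$, to be chosen at the end. The letter $c$ denotes constants independent of $C$ and $s$. The symbol $c_s$ denotes constants independent of $C$. Both may change from line to line. We call a quantity \emph{small} if it is at most
\[
c\,\delta/s+c_s\beta.
\]

\begin{step}\label{step:basic}
\underline{Setup:} let $g_C:X_C\to Z_C$ be the Stein factorization of $X_C\to Z\times_YC$. The variety $Z_C$ is normal of dimension $\nu+1$. On it, $N_Z$ is nef and ample over $C$, so $N_Z+tF$ is ample for all $t>0$. In particular, $\psi(N)\geq0$. The number $v=N^\nu\cdot A^d\cdot F$ is positive and independent of $C$.

\underline{Goal:} we prove that
\begin{equation}\label{eq:basic}
\frac{N^{\nu+1}\cdot A^d}{v}=\frac{N_Z^{\nu+1}}{rN_Z^\nu\cdot F}\leq(\nu+1)\psi(N)
\quad\text{and}\quad N^\nu\cdot A^{d+1}\leq c\,\delta.
\end{equation}
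The equality is the projection formula, and the first inequality is Lemma \ref{lem:siu} on $Z_C$. The number $N^\nu\cdot A^{d+1}$ is the degree on $C$ of a fixed line bundle on $Y$, namely the corresponding Deligne pairing. This gives the second inequality.
\end{step}

\begin{step}\label{step:pigeon}
\underline{Goal:} we find a nef Cartier divisor $P=A+mN-tF$, with $r\mid m$ and $0<m\leq c_s$, such that $P^{d+1}\cdot N^\nu$ is small.

Let $\tau(m)$ be the supremum of the $t$ for which $A+mN-tF$ is nef. It is non-negative and non-decreasing in $m$. Intersecting with $N^\nu\cdot A^d$ and using \eqref{eq:basic}, we get
\begin{equation}\label{eq:tau}
\tau(m)\leq c\,\delta+c\,m\psi(N).
\end{equation}
Put $m_0=r$, and let $m_{i+1}$ be the least multiple of $r$ that exceeds
\[
2m_i+(A+2m_iN)\cdot A^{n-1}\cdot F.
\]
This sequence does not depend on $C$. Lemma \ref{lem:threshold} gives $\psi(A+2m_iN)\leq\tau(m_{i+1})$. For some $i<s$ we have $\tau(m_{i+1})-\tau(m_i)\leq\tau(m_s)/s$, which is small by \eqref{eq:tau}. Put $m=m_i$ and $t=\lfloor\tau(m)\rfloor$. Then $P$ is nef, and
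\[
\psi(P+mN)\leq\tau(m_{i+1})-\tau(m_i)+1
\]
is small. Since $N^{\nu+1}\cdot F\equiv0$, we have $(P+mN)^n\cdot F\leq c\,m^\nu$. So Lemma \ref{lem:siu} yields
\[
m^\nu P^{d+1}\cdot N^\nu\leq(P+mN)^{n+1}\leq c\,m^\nu\psi(P+mN).
\]
The factor $m^\nu$ cancels, and $P^{d+1}\cdot N^\nu$ is small.
\end{step}

\begin{step}\label{step:slice}
\underline{Setup:} let $\Gamma\subseteq Z_C$ be a general complete intersection of $\nu$ members of a very ample multiple of $N_Z+F$. It is a smooth irreducible curve, over which $g_C$ is flat, and its generic point maps to $Z^\circ$. Let $\Gamma'\to\Gamma$ be an iterated Frobenius, so high that the generic point lifts to $Z'$ and
\[
\gen(\Gamma')\leq\deg(\Gamma'/C).
\]
Let $W$ be the normalization of the variety $(X_C\times_{Z_C}\Gamma')_{\mathrm{red}}$:
\[
\xymatrix{W\ar[r]\ar[d]_h&X_C\ar[d]^{g_C}\\ \Gamma'\ar[r]&Z_C\ar[r]&C.}
\]
We take $\psi_W$ with respect to $C$. Put
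\[
L=K_{X_C}+P+2F\equiv P+N+2\gen(C)F.
\]

\underline{Goal:} we show that $\psi_W(L)$ is small, with constants independent of $\Gamma$.

The divisor $L$ is nef, and the class of the image of $W$ is proportional to $(rN+F)^\nu$. Lemma \ref{lem:siu} therefore gives
\[
\psi_W(L)\leq\frac{L^{d+1}\cdot(rN+F)^\nu}{L^d\cdot F\cdot(rN+F)^\nu}
=\frac{L^{d+1}\cdot N^\nu+\frac\nu rL^{d+1}\cdot N^{\nu-1}\cdot F}{v}.
\]
The second term of the numerator is absent if $\nu=0$. Otherwise it depends only on $m$, so it is at most $c_s$. The first term equals
\[
P^{d+1}\cdot N^\nu+(d+1)\big(N^{\nu+1}\cdot A^d+2\gen(C)v\big).
\]
This is small by Step \ref{step:pigeon} and \eqref{eq:basic}.
\end{step}

\begin{step}\label{step:phi}
\underline{Setup:} let $\Phi$ be the divisor class on $X_C$ of the linear system without fixed components that defines $\varphi$.

\underline{Goal:} we show that $\psi_W(\Phi)$ is small.

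The trace on $X_\eta$ is the relative trace followed by the trace of the field $k(C)$. By (A1), it maps onto $H^0(X_\eta,L)$. So $H^0(X_C,L)$ spans $H^0(X_\eta,L)$, by Lemma \ref{lem:sections}\eqref{itm:span}. Let $G$ be the fiber of $\sG$ over the generic point of $\Gamma'$. The divisor $mN$ is free on $X_\eta$ and trivial on $G$. By (A2), there are therefore sections $\mathbf e=(e_1,\dots,e_\rho)$ in $H^0(X_C,L)$ that restrict to a basis of $H^0(G,L)\cong H^0(G,\sA)$. After applying a general element of the Zariski dense subgroup $\GL_\rho(k)$, this basis is general in the sense of Lemma \ref{lem:intrinsic}.

Let $\mathcal E\subseteq h_*\sO_W(lL)$ be the subsheaf generated by the monomials of degree $l$ in $\mathbf e$. Its rank is $\rho_l=h^0(G,\sA^l)$, and the Pl\"ucker coordinates of $[G]_{\mathbf e}$ are sections of $\det\mathcal E$. If $B$ is a divisor on $\Gamma'$ with $\deg B>l\psi_W(L)\deg(\Gamma'/C)$, then $\mathcal E(-B)$ has no section. By Riemann--Roch,
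\[
\deg\mathcal E\leq\rho_l\big(l\psi_W(L)\deg(\Gamma'/C)+\gen(\Gamma')\big)
\leq\rho_l\big(l\psi_W(L)+1\big)\deg(\Gamma'/C).
\]
The $u_i([G]_{\mathbf e},\mathbf e)$ are global sections of $jL+j'h^*\det\mathcal E$ on $W$, and they define $\varphi|_W$. Since $\Gamma$ is general, the base locus of $\varphi$ on $X_C$ pulls back to a set of codimension at least two in $W$. Hence $jL+j'h^*\det\mathcal E-\Phi$ has a non-zero section on $W$. It follows that
\[
\psi_W(\Phi)\leq j\psi_W(L)+j'\rho_l\big(l\psi_W(L)+1\big).
\]
The numbers $j$, $j'$, $l$ and $\rho_l$ were fixed in Section \ref{sec:intrinsic}, independently of $C$ and $s$. So $\psi_W(\Phi)$ is small by Step \ref{step:slice}.
\end{step}

\begin{step}\label{step:model}
\underline{Goal:} we show that $\delta$ is small.

Put $M=K_{X_C}+(n+2)(rN+\Phi)+2F$. On $W$, the divisor $M-(n+2)\Phi$ is the pullback of a $\bQ$-divisor on $\Gamma'$. Its degree is at most $c\beta\deg(\Gamma'/C)$, because \eqref{eq:basic} gives
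\[
\frac{N_Z\cdot\Gamma}{F\cdot\Gamma}=\frac{N_Z^{\nu+1}}{N_Z^\nu\cdot F}+\nu\leq c\beta.
\]
So $\psi_W(M)$ is small by Step \ref{step:phi}. A given effective divisor on $X_C$ does not contain the image of $W$ if $\Gamma$ is general. Therefore $\psi(M)$ is small.

Let $X'$ be the normalized graph of $\varphi$ on $X_C$. The divisor $rN+\varphi^*\sO(1)$ on $X'$ is nef and free over $C$. It is big over $C$ by Lemma \ref{lem:intrinsic}. Apply Lemma \ref{lem:sections}\eqref{itm:bir} to it, and push the sections forward to $X_C$. We obtain $n+2$ sections of $M$ that map $X_\eta$ birationally onto a hypersurface $S$. Let $X''$ be the normalized graph of this map, and $D$ the pullback to $X''$ of a hyperplane. Then $D$ is nef, $D^{n+1}=\hgt(S)$, $D^n\cdot F=\deg S$ and $\psi_{X''}(D)\leq\psi(M)$. By Lemma \ref{lem:siu},
\[
\hgt(S)\leq(n+1)\deg(S)\,\psi(M).
\]
Choose $A_1$ as in Lemma \ref{lem:height}, such that $A_1-N-(n+2)(rN+A_2)$ is free. This choice is independent of $C$ and $s$. On $X_\eta$, the divisor $A_1-M$ has a non-zero section, so our map is also given by sections of $A_1$. Thus $\deg S\leq c$, and Lemma \ref{lem:height} shows that $\delta\leq c\hgt(S)$ is small.
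\end{step}

\begin{step}
\underline{Goal:} we deduce the theorem.

We have shown that $\delta\leq c\,\delta/s+c_s\beta$, with $c$ independent of $s$. Fix $s\geq2c$. This gives a constant $c'$ such that
\[
\delta\leq c'\big(\psi(N)+\gen(C)+1\big)
\]
for every $C\to Y$ meeting $U$. Compose $C\to Y$ with a Frobenius of degree $q$. This multiplies $\delta$ by $q$ and preserves the genus. It also multiplies $\psi(N)$ by $q$, as one sees by pulling back and pushing forward effective divisors. Letting $q\to\infty$, we get $\delta\leq c'\psi(N)$.

By Lemma \ref{lem:threshold}, $(b+2)N-\psi(N)F$ is nef on $X_C$, where $b=N\cdot A^{n-1}\cdot F$ is independent of $C$. Hence $N-\varepsilon f^*H$ is nef on $X_C$ for $\varepsilon=1/(c'(b+2))$. It remains to take for $C$ the normalization of $\gamma$.\qedhere
\end{step}
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Now $Y$ is again an arbitrary projective scheme.

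\begin{lem}\label{lem:trivial}
Every $N_Z$-trivial curve in $Z$ is contained in a class.
\end{lem}

\begin{proof}
Let $Y'$ be its image in $Y$. If $Y'$ is not contained in a class, then it is a curve over which $f$ has maximal variation. This contradicts Theorem \ref{thm:technical} for the family over $Y'$. So Lemma \ref{lem:classes}\eqref{itm:curve} applies.
\end{proof}

\begin{lem}\label{lem:glue}
Let $Z_0\subseteq Z$ be a reduced closed subscheme, with the induced relation. Let $T\to Z_0$ be a morphism from a reduced projective scheme whose image meets every class of $Z_0$. If $N_Z$ is semi-ample on $T$, then it is semi-ample on $Z_0$.
\end{lem}

\begin{proof}
Let $\pi:T\to Q$ be the contraction defined by $N_Z$, with $\pi_*\sO_T=\sO_Q$. By Lemma \ref{lem:trivial}, each fiber of $\pi$ maps into one class. So $\approx$ induces a closed equivalence relation on $Q$. Its classes are finite, because the ample divisor induced by $N_Z$ on $Q$ is numerically trivial on them by Lemma \ref{lem:classes}\eqref{itm:torsion}. Let $Q\to\overline Q$ be the quotient given by Theorem \ref{thm:quotient}.

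Let $Z_1\subseteq Z_0\times\overline Q$ be the reduced image of the closed set of related pairs in $Z_0\times T$. The projection $Z_1\to Z_0$ is proper and bijective on closed points, so it is a finite universal homeomorphism. The closed fibers of $Z_1\to\overline Q$ map onto the classes. By Lemma \ref{lem:classes}\eqref{itm:torsion} and Theorems \ref{thm:keel} and \ref{thm:CT}, $N_Z$ is semi-ample over $\overline Q$. Being numerically trivial on the fibers, it has a multiple that descends to a line bundle $N_1$ on the Stein factorization $Q_1$ of $Z_1\to\overline Q$.

The scheme $Q\times_{\overline Q}Q_1$ is finite and surjective over both factors. It is dominated by $T\times_{\overline Q}Z_1$, which maps into the relation in $Z\times Z$. By Lemma \ref{lem:classes}\eqref{itm:num}, the pullback of $N_1$ to $Q\times_{\overline Q}Q_1$ is numerically equivalent to the pullback of an ample $\bQ$-divisor on $Q$. So $N_1$ is ample. Hence $N_Z$ is semi-ample on $Z_1$, and also on $Z_0$ by Theorem \ref{thm:keel}.
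\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with \eqref{itm:semi}. For a closed subset $Y'\subseteq Y$, let $Z_{Y'}$ be its reduced preimage in $Z$. We show by noetherian induction on $Y'$ that $N_Z$ is semi-ample on $Z_{Y'}$. There are three cases.
\begin{itemize}
\item If $Y'$ is reducible, with components $Y_i$, apply Lemma \ref{lem:glue} to $T=\bigsqcup Z_{Y_i}$.
\item If $Y'$ is irreducible and the variation over $Y'$ is not maximal, then every class in $Y'$ has positive dimension. So every class meets a hyperplane section $Y''$ of $Y'$. Then $Z_{Y''}$ meets every class in $Z_{Y'}$, and Lemma \ref{lem:glue} applies to $T=Z_{Y''}$.
\item If $Y'$ is irreducible and the variation over $Y'$ is maximal, take $U\subseteq Y'$ as in Theorem \ref{thm:technical}. Choose $a>0$ such that $H_Z=N_Z+aH$ is ample on $Z$. There is an $\varepsilon'>0$ with $N_Z\cdot\gamma\geq\varepsilon'H_Z\cdot\gamma$ for all curves $\gamma\subseteq Z_{Y'}$ whose image meets $U$. Let $V\subseteq Z_{Y'}$ be a subvariety of dimension $w\geq1$ whose image meets $U$. Apply the inequality to general complete intersection curves in $V$, and pass to the limit from ample to nef divisors. This gives
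\[
N_Z^{i+1}\cdot H_Z^{w-i-1}\cdot V\geq\varepsilon'N_Z^i\cdot H_Z^{w-i}\cdot V\qquad(0\leq i<w).
\]
So $N_Z^w\cdot V>0$. Therefore all subvarieties of $Z_{Y'}$ on which $N_Z$ is not big lie in $Z_{Y'\setminus U}$. Theorem \ref{thm:keel} concludes this case.
\end{itemize}
Thus $N_Z$ is semi-ample on $Z_{\mathrm{red}}$, and hence on $Z$. This proves \eqref{itm:semi}.

Point \eqref{itm:iso} follows from Lemma \ref{lem:trivial}. Under the assumption of \eqref{itm:ample}, it shows that every $N_Z$-trivial curve lies in a fiber of $Z\to Y$. As $N_Z$ is ample over $Y$, there is no such curve. So the semi-ample divisor $N_Z$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special} and Corollary \ref{cor:abundance}]
A variety with a ruled Iitaka fiber is uniruled. So Theorem \ref{thm:main} applies, after replacing $Y$ by the image of $f$. For the corollary, write $K_X=K_{X/Y}+f^*K_Y$.
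\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
By the classification of surfaces \cite{Bad01}, the canonical divisor of every geometric fiber is semi-ample. Hence $K_{X/Y}$ is $f$-semi-ample by Theorem \ref{thm:CT}. There are no quasi-elliptic fibrations for $p\geq5$. So an Iitaka fiber is a point, an elliptic curve, or a smooth surface of Kodaira dimension zero. None of these is ruled, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
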